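\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\title[Birational boundedness of Fano varieties]{Birational boundedness of Fano varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J45, 14G17, 13A18.}
\keywords{Fano varieties, boundedness, imperfect fields, valuations, positive characteristic.}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bw}{\mathbf{w}}
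\newcommand{\wt}{\widetilde}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\begin{abstract}
Fix a prime $p$, a dimension $n$ and $\epsilon>0$. We prove that $n$-dimensional $\epsilon$-lc weak Fano varieties in characteristic $p$ have bounded anticanonical volume and are birationally bounded. We also bound their $\alpha$-invariants from below and show that a fixed multiple of $-K_X$ defines a birational map. The proofs assume neither resolution of singularities nor the minimal model program.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Borisov--Alexeev--Borisov (BAB) conjecture predicts that $\epsilon$-lc Fano varieties of a given dimension form a bounded family. Birkar proved it in characteristic zero \cite{Bir19, Bir21}. His proof uses resolution of singularities, the minimal model program and Kawamata--Viehweg vanishing. In positive characteristic the first two are open in general, and the third is false.

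A further difficulty in characteristic $p$ is that an induction on dimension leads to generic fibres, which are defined over imperfect fields. With the BAB conjecture for threefolds in view, Tanaka \cite{Tan24} bounded the anticanonical embeddings and the volumes of regular del Pezzo surfaces over such fields. Here we prove the birational form of the conjecture in every dimension and every positive characteristic.

\begin{thm}[Theorems \ref{t-bir} and \ref{t-alpha}]\label{intro-main}
Fix a prime $p$, an integer $n\geq1$ and a real number $\epsilon>0$. There is an integer $m>0$ with the following property. Let $X$ be an $n$-dimensional $\epsilon$-lc projective variety over an algebraically closed field of characteristic $p$, with $-K_X$ nef and big. Then
\begin{enumerate}
\item $|-mK_X|$ defines a birational map;
\item $(X,\frac1mD)$ is lc for every effective $\Q$-divisor $D\sim_\Q-K_X$;
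\item $(-K_X)^n\leq m$.
\end{enumerate}
\end{thm}

\begin{cor}[Corollary \ref{c-bdd}]
For fixed $p$, $n$ and $\epsilon$, the varieties in Theorem \ref{intro-main} are birationally bounded.
\end{cor}

Part (1) is a case of the next result. It also applies to polarised Calabi--Yau varieties and to minimal models of general type.

\begin{thm}[Theorem \ref{t-bir}]\label{intro-bir}
Fix $p$, $n$ and $\epsilon$. There is an integer $m_0$ with the following property. Let $X$ be an $n$-dimensional $\epsilon$-lc projective variety over an algebraically closed field of characteristic $p$, with $K_X$ or $-K_X$ nef. Let $N$ be a nef and big $\Q$-Cartier $\Z$-divisor such that $N-K_X$ is pseudo-effective. Then $|mN|$ defines a birational map for all $m\geq m_0$.
\end{thm}

\begin{rem}
Our constants are not explicit, and they may depend on $p$. We do not prove that the varieties in Theorem \ref{intro-main} are bounded up to isomorphism, which is the full BAB conjecture.
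\end{rem}

\subsection{Description of proofs}

\subsubsection{Sketch of Theorems \ref{intro-main} and \ref{intro-bir}}
Take a sequence of counterexamples. In Section \ref{s-fib} we construct subfields $B\subset k(X)$ such that $k(X)/B$ has bounded complexity, while the polarisation is very positive in the directions of the base. The fields $B$ are imperfect in general. In Section \ref{s-main} we show that the failure of either theorem gives valuations of $k(X)/B$ whose log discrepancy is small compared with their size. Theorem \ref{t-approx} converts such a valuation into a prime divisor of log discrepancy less than $\epsilon$, a contradiction.

\subsubsection{Sketch of Theorem \ref{t-approx}}
This theorem replaces resolution of singularities and the theory of complements. For a monomial valuation it is Dirichlet's approximation theorem, as in the toric case \cite{BB92}. The task is therefore to approximate a valuation $v$ by Abhyankar valuations fast enough.

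The log discrepancy of $v$ is a supremum over rational functions, defined by a Cartier operator. Let $\delta_\lambda(v)$ be the error made by using only functions of degree at most $\lambda$. There are three steps.
\begin{enumerate}
\item Without changing its values in degree $\leq\lambda$ or increasing its log discrepancy, an Abhyankar valuation can be replaced by one that has monomial coordinates of degree $O(\lambda)$ (Proposition \ref{p-level}). This is where we use induction on dimension.
\item The distance from such a replacement to $v$ is $O(\delta_\lambda(v)/\lambda)$ (Lemma \ref{l-dist}). This rests on the Bloch--Kato--Gabber theorem.
\item If $v$ nearly minimises the log discrepancy, then $\delta_\lambda(v)$ decays faster than any given power of $\lambda$ over a long range of $\lambda$ (Proposition \ref{p-decay}).
\end{enumerate}
Dirichlet's theorem in degree $\lambda$ costs only a fixed power of $\lambda$, so (3) suffices.

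\subsection{Related results}

Alexeev proved the BAB conjecture for surfaces in all characteristics \cite{Ale94}. Over imperfect fields, \cite{Tan24} was followed by \cite{BM, BD, Tan26}, and Bhutani, Tanaka and Waldron proved that $\epsilon$-lc weak del Pezzo surfaces over an $F$-finite field are bounded \cite{BTW}. For threefolds there are partial results by Das, Zhuang and Sato \cite{Das, Zhu, Sat}. Boundedness of $\epsilon$-lc weak Fano threefolds in large characteristic is due to J.~Liu and X.~Jiang; see \cite{Jia26} and the references there. In arbitrary dimension, Jiang proved effective birationality for strongly $F$-regular weak Fano varieties of fixed index prime to $p$ \cite{Jia25}, and Luo proved boundedness when the global $F$-signature is bounded below \cite{Luo}. The characteristic zero model for Theorem \ref{intro-bir} is \cite{Bir23}.

Several of our tools adapt earlier ideas. Canton defined log discrepancies of valuations by Cartier operators \cite{Can}; compare Temkin's K\"ahler seminorm \cite{Tem16}. Theorem \ref{t-approx} plays the role that Birkar's bound on lc thresholds \cite{Bir21} plays in characteristic zero, and it is close in spirit to the Jonsson--Musta\c{t}\u{a} conjecture \cite{JM12, Xu20}. Section \ref{s-fib} is a characteristic $p$ version of the Seshadri-exceptional fibrations of Nakamaye and Hwang--Keum \cite{HK03}, with derivatives replaced by the operators of Christol's theorem \cite{Chr79}. Producing sections by the trace of Frobenius goes back to Smith and Keeler; see \cite{MS14, Tan24}.

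\section{Preliminaries}

\subsection{Notation}\label{ss-notation}

\begin{enumerate}
\item The prime $p$ is fixed, and all constants may depend on it. We always write $q=p^e$. The letter $C$ denotes positive constants that may change from line to line.
\item A \emph{function field} $K/k$ is a finitely generated extension of a field $k$ of characteristic $p$ with $[k:k^p]<\infty$. Its transcendence degree is denoted by $n$, so $[K:K^p]=p^n[k:k^p]$. If $g=(g_j)$ is a $p$-basis of $K$, then the monomials $g^a$ with $0\leq a_j<q$ form a basis of $K$ over $K^q$. We abbreviate this range to $a<q$.
\item Unless stated otherwise, \emph{valuations} are real valued and trivial on $k$. The trivial valuation is allowed. A \emph{semivaluation} on a ring may also take the value $+\infty$ on nonzero elements. For a finite-dimensional $k$-subspace $V\subset K$, put
\[
d_V(v,w):=\max_{0\neq h\in V}|v(h)-w(h)|.
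\]
\item A family $(h_j)$ is \emph{orthogonal} for $v$ if $v(\sum c_jh_j)=\min v(c_jh_j)$ for all $c_j\in k$. Any $V$ as above has a basis that is orthogonal for two given valuations at once. Elements $g_1,\dots,g_r$ are \emph{independent} for $v$ if their monomials are orthogonal. Equivalently, their initial forms in the graded ring of $v$ are algebraically independent over $k$.
\item A valuation, with values in any ordered group, is \emph{Abhyankar} if it has $n$ independent elements. Restrictions to subfields, extensions to finite extensions, and composites of Abhyankar valuations are Abhyankar. The Abhyankar valuations with value group $\Z$ are the \emph{divisorial} valuations $\ord_E$.
\item A \emph{Cartier operator} on $K$ is a nonzero additive map $\Phi$ with $\Phi(x^py)=x\Phi(y)$. Every other one has the form $\Phi(c\,\cdot)$ with $c\in K^\times$. A nonzero absolute differential form $\eta$ of top degree gives the operator $\Phi_\eta(x)=\mathrm{Car}(x\eta)/\eta$, where $\mathrm{Car}$ is the classical Cartier map. If $x=\sum_{a<p}x_a^pg^a$, then $\Phi_{dg}(x)=x_{(p-1,\dots,p-1)}$ and $\Phi_{d\log g}(x)=x_0$.
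\item Let $X$ be a normal variety and $E$ a prime divisor on a normal birational model. For a $\Q$-Cartier divisor $D$, the coefficient of $E$ in the pullback of $D$ is $D(E)$. The log discrepancy of $E$ is $A_X(E)$. We call $X$ \emph{$\epsilon$-lc} if $K_X$ is $\Q$-Cartier and $A_X(E)\geq\epsilon$ for all $E$.
\end{enumerate}

\begin{dfn}[cf.\ \cite{Can}]
The \emph{log discrepancy} of a valuation $v$ with respect to $\Phi$ is
\[
a(v)=a_\Phi(v):=\frac1{p-1}\sup\{v(h)\mid\Phi(h)=1\}\in\R\cup\{+\infty\}.
\]
\end{dfn}

The following formulas are immediate:
\begin{equation}\label{e-basic}
q\,v(\Phi^ex)\geq v(x)-(q-1)a(v),\quad
a_{\Phi(c\,\cdot)}(v)=a_\Phi(v)-\frac{v(c)}{p-1},\quad
a_{\Phi_{f\eta}}(v)=a_{\Phi_\eta}(v)+v(f).
\end{equation}
A computation with a $p$-basis of $\MO_E$ gives $a_{\Phi_\eta}(\ord_E)=1+\ord_E(\eta)$. We extend $\Phi$ to $K(s)$ by $\Phi(\sum c_js^j)=\sum\Phi(c_{pj+p-1})s^j$. A \emph{Gauss extension} of $v$ to $K(s)$ is one with $v(\sum c_js^j)=\min(v(c_j)+jv(s))$. Its log discrepancy is $a(v)+v(s)$.

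\subsection{Summary of known results}

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{Cut}}]\label{t-LU}
Let $\bw$ be an Abhyankar valuation of $K/k$ of any rank. It dominates a regular local ring of $K$, essentially of finite type over $k$, that has the same residue field as $\bw$ and has regular parameters $z_1,\dots,z_\rho$ whose values form a basis of the value group. By a unimodular monomial change of the $z_j$, one can keep these properties and make finitely many given elements of $K^\times$ equal to units times Laurent monomials in the $z_j$.
\end{thm}

\begin{thm}[{\cite{NS}}]\label{t-key}
Let $v$ be a valuation of $K(x)$ and let $0\neq f\in K[x]$. There is a monic nonconstant $Q\in K[x]$ such that
\[
v_Q\Big(\sum f_jQ^j\Big):=\min v(f_jQ^j)\qquad(\deg f_j<\deg Q)
\]
is a valuation and $v_Q(f)=v(f)$.
\end{thm}

\begin{thm}[{Bloch--Kato--Gabber, \cite[Theorem 2.1]{BK86}}]\label{t-BKG}
Let $F$ be a field with $[F:F^p]=p^N$. Every $\eta\in\Omega_F^N$ with $\mathrm{Car}(\eta)=\eta$ is a finite sum of forms $d\log g_1\wedge\dots\wedge d\log g_N$ with $g_j\in F^\times$.
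\end{thm}

\begin{thm}\label{t-dJ}
For each $D$ there is $C$ with the following property. Let $k$ be a field of characteristic $p$, and let $Z\subset\mathbb P^D_k$ be an irreducible component of a set defined by forms of degree $\leq D$. There are an extension $k'/k$ of degree $\leq C$, a smooth geometrically connected $Y\subset\mathbb P^C_{k'}$ of degree $\leq C$, and a generically finite surjection $Y\to Z$ of degree $\leq C$ under which a hyperplane pulls back to a divisor of degree $\leq C$.
\end{thm}

\begin{proof}
Apply \cite[Theorem 4.1]{dJ96} to the components of a geometric generic fibre of the universal family. Spread out over a finite cover of an open subset of the base, and use noetherian induction.
\end{proof}

\section{Log discrepancies of valuations}

This section contains the facts on valuations that do not involve degrees. Subsection \ref{ss-abh} treats Abhyankar valuations. Subsection \ref{ss-constr} gives a way to construct valuations of small log discrepancy.

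\subsection{Abhyankar valuations}\label{ss-abh}

Fix a function field $K/k$ and a Cartier operator $\Phi$.

\begin{lem}\label{l-orthant}
Let $\bw$ be an Abhyankar valuation of any rank and let $\MH\subset K^\times$ be finite. There are $z_1,\dots,z_\rho,f_0\in K^\times$ with $\bw(z_j)>0$ and $\Phi(f_0)=1$, and Abhyankar valuations $w_\alpha$ for $\alpha\in\R_{\geq0}^\rho$, such that the following hold.
\begin{enumerate}
\item For each $h\in\MH\cup\{f_0\}$ there is $m\in\Z^\rho$ with $\bw(h)=\langle m,\bw(z)\rangle$ and $w_\alpha(h)=\langle m,\alpha\rangle$.
\item A family of monomials in the elements of $\MH$ that is orthogonal for $\bw$ is orthogonal for every $w_\alpha$.
\item $(p-1)a(w_\alpha)=w_\alpha(f_0)$.
\item If $\pi$ is an order preserving homomorphism from the value group to $\R$, then $\pi\circ\bw=w_\alpha$ for $\alpha=\pi(\bw(z))$.
\end{enumerate}
We call the family $(w_\alpha)$ an \emph{orthant}.
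\end{lem}

\begin{proof}
Take $z$ as in Theorem \ref{t-LU}, and let $y$ lift a $p$-basis of the residue field $k(\bw)$. Then $(z,y)$ is a $p$-basis of $K$. Write $\Phi=\Phi_0(f_0^{-1}\,\cdot)$ with $\Phi_0=\Phi_{d\log(z,y)}$. Monomial changes of $z$ do not alter $\Phi_0$, so we may assume that $f_0$ and the elements of $\MH$ are units times monomials. Let $w_\alpha$ be the monomial valuation with $w_\alpha(z)=\alpha$. It depends continuously on $\alpha$. As $\bw$ is monomial too, (1) and (4) hold.

If all $\alpha_j>0$, then $\bw$ and $w_\alpha$ give the local ring the same graded ring $k(\bw)[z]$, and a unit times a monomial has the same initial form for both. This gives (2) and shows that $w_\alpha$ is Abhyankar. It also shows that the monomials in $(z,y)$ with exponents $<p$ are orthogonal over $K^p$. Hence $a_{\Phi_0}(w_\alpha)=0$, which is (3). Orthogonality passes to the boundary of the orthant by continuity.
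\end{proof}

Let $w$ be a real Abhyankar valuation. We write $\wt h$ for the initial form of $h\in K^\times$, and $\wt K$ for the fraction field of the graded ring of $w$. Thus $\wt K=k(w)(z)$ is a function field over $k$ of transcendence degree $n$. Put $\wt\Phi(\wt h)=\wt{\Phi h}$ if $p\,w(\Phi h)=w(h)-(p-1)a(w)$, and $\wt\Phi(\wt h)=0$ otherwise. This defines a Cartier operator $\wt\Phi$ on $\wt K$, which is nonzero by Lemma \ref{l-orthant}(3). Valuations of $\wt K$ serve as tangent directions at $w$.

\begin{lem}\label{l-direction}
Let $u$ be an Abhyankar valuation of $\wt K$ and let $V\subset K$ be finite-dimensional. For all small $t>0$ there is an Abhyankar valuation $w_t$ with
\[
w_t(h)=w(h)+t\,u(\wt h)\quad(0\neq h\in V),\qquad a(w_t)\leq a(w)+t\,a_{\wt\Phi}(u).
\]
Moreover, given elements that are independent for the lexicographic valuation $\bw(h)=(w(h),u(\wt h))$ can be kept independent for $w_t$.
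\end{lem}

\begin{proof}
The valuation $\bw$ is the composite of $w$ and $u|_{k(w)}$, so it is Abhyankar. Apply Lemma \ref{l-orthant} to the given elements and a $\bw$-orthogonal basis of $V$. Write $\bw(z)=(\alpha,\beta)$ and put $w_t:=w_{\alpha+t\beta}$. Only the bound on $a(w_t)$ needs proof. Since $w=w_\alpha$, we have $w(f_0)=(p-1)a(w)$. So $\wt\Phi(\wt f_0)=1$, and $u(\wt f_0)\leq(p-1)a_{\wt\Phi}(u)$.
\end{proof}

\begin{lem}\label{l-finite}
Let $V,W\subset K$ be finite-dimensional, let $\MH\subset K^\times$ be finite, and let $v$ be a valuation. Let $\mathcal A$ be the set of valuations that have $n$ independent elements in $W$. There are finitely many orthants such that the following hold.
\begin{enumerate}
\item On each of them, $a(w_\alpha)$ and $w_\alpha(h)$ for $h\in\MH$ are rational linear forms in $\alpha$. Moreover $d_V(w_\alpha,v)$ is a maximum of finitely many affine functions with coefficients in $\Q+v(K^\times)$.
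\item For each $w\in\mathcal A$, one of the orthants contains a valuation $w_\alpha$ with
\[
w_\alpha|_\MH=w|_\MH,\qquad a(w_\alpha)\leq a(w),\qquad d_V(w_\alpha,v)\leq d_V(w,v),
\]
and each subset of $\MH$ that is independent for $w$ is independent on this whole orthant.
\end{enumerate}
\end{lem}

\begin{proof}
Say that an orthant satisfying (1) \emph{covers} $w$ if (2) holds for it. If no finite set of orthants covers $\mathcal A$, then there is an ultrafilter on $\mathcal A$ such that each orthant fails to cover almost all $w$. It defines a valuation $\bw$ on the ultrapower $K^*$, with values in the ultrapower of $\R$. This valuation has $n$ elements of $k^*W$ that are independent over $k^*$. Their coefficients generate a finitely generated field $k'\supset k$, and $\bw$ is Abhyankar on $Kk'/k'$. Hence it is Abhyankar on $Kk'/k$, and so on $K/k$.

Choose a basis $(e_l)$ of $V$ that is orthogonal for $\bw$ and $v$, and apply Lemma \ref{l-orthant} to $\MH\cup\{e_l\}$. Then $d_V(w_\alpha,v)=\max_l|w_\alpha(e_l)-v(e_l)|$, so (1) holds. For almost all $w$, the valuation $w_\alpha$ with $\alpha=w(z)$ agrees with $w$ on $\MH$, on the $e_l$ and on $f_0$. A subset of $\MH$ that is independent for almost all $w$ is independent for $\bw$. So this orthant covers almost all $w$, a contradiction.
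\end{proof}

\begin{lem}\label{l-density}
Let $a(v)<\infty$, let $V\subset K$ be finite-dimensional, and let $\eta>0$. There is an Abhyankar valuation $w$ with $w|_V=v|_V$ and $a(w)<a(v)+\eta$.
\end{lem}

\begin{proof}
By \eqref{e-basic}, the assertion for $v$ does not depend on $\Phi$. It is clear for the trivial valuation, and it passes from a valuation to its Gauss extensions.

\emph{Finite extensions.} Let $K/K_0$ be finite, and assume the assertion for the nontrivial valuation $v_0=v|_{K_0}$. Fix a nonzero $K_0$-linear map $T\colon K\to K_0$ and a Cartier operator $\Phi_0$ on $K_0$. Define $\Phi$ by $T(x\Phi(y))=\Phi_0(T(x^py))$, so that $T\Phi=\Phi_0T$.

A nontrivial valuation has finite log discrepancy if and only if all $K^p$-linear forms on $K$ are continuous. This means that $[\widehat K:\widehat K^p]=[K:K^p]$, that is, that the completion $\widehat K$ is separable over $K$. Finite extensions preserve the $p$-degree, so this condition passes up and down finite extensions. Let $u$ be a nontrivial valuation of $K_0$ with $a(u)<\infty$. Then $K\otimes_{K_0}\widehat K_0=\prod_{w|u}\widehat K_w$, and $T$ has nonzero components $T_w$. Put $\beta(w)=\inf_y(u(T_wy)-w(y))$. Computing $\inf_y(p\,u(T_w\Phi y)-w(y))$ from both sides of $T_w\Phi=\Phi_0T_w$ gives $p\beta(w)-(p-1)a(w)=\beta(w)-(p-1)a(u)$. Hence
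\[
a(w)=a(u)+\beta(w).
\]

Let $v=v_1,v_2,\dots$ be the extensions of $v_0$. Enlarge $V$ to contain $1$ and some $f$ with $\Phi(f)=1$. By weak approximation there is $y\in K$ such that $v_0(Ty)+a(v_0)<v(y)+a(v)+\eta/2$, and such that $v_j(y)-v(y)$ is as large as we wish for $j>1$. Choose an Abhyankar valuation $u$ with $a(u)<a(v_0)+\eta/2$ that agrees with $v_0$ on $Ty$, on some element of nonzero value, and on the coefficients of the characteristic polynomials of all elements of $V+yV$. Some extension $w$ of $u$ satisfies
\[
w(y)+a(w)\leq u(Ty)+a(u)<v(y)+a(v)+\eta.
\]
Newton polygons show that for $h\in V+yV$, the value $w(h)$ is one of the $v_j(h)$. In particular $a(w)\geq\min_jv_j(f)/(p-1)$. This forces $w(y)=v(y)$, and so $a(w)<a(v)+\eta$. For $0\neq h\in V$ the values $v_j(h)$ lie in a fixed finite set, so $w(yh)=v_j(yh)$ forces $j=1$. Thus $w(h)=v(h)$.

\emph{Induction on $n$.} By the above we may assume that $K=K_1(x)$, that $V\subset K_1[x]$, and that $\Phi$ is extended from $K_1$. Apply Theorem \ref{t-key} to the product of the members of an orthogonal basis of $V$. Since $v_Q\leq v$ on $K_1[x]$, we get $v_Q|_V=v|_V$. If $\deg f<\deg Q$ and $j<p$, then $\deg\Phi(fQ^j)<\deg Q$. So $v_Q$ and $v$ agree on both $fQ^j$ and $\Phi(fQ^j)$. Applying this to the terms of a $Q$-expansion gives $a(v_Q)\leq a(v)$. Finally, $K$ is finite over $K_1(Q)$, on which $v_Q$ is a Gauss extension of $v|_{K_1}$.
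\end{proof}

\subsection{A construction of valuations}\label{ss-constr}

A \emph{seminorm} on a ring $A$ of characteristic $p$ is a map $\nu\colon A\to\R\cup\{-\infty\}$ with $\nu(0)=-\infty$, $\nu(1)\leq0$, $\nu(xy)\leq\nu(x)+\nu(y)$ and $\nu(x+y)\leq\max(\nu(x),\nu(y))$. Its spectral seminorm is $\bar\nu(x)=\lim\nu(x^j)/j$. The next proof follows the smoothing of seminorms in \cite[1.3.2]{BGR}, together with the standard argument that a Cartier operator extends to the normalisation.

\begin{lem}\label{l-boundary}
Let $\Psi\colon A\to A$ be additive with $\Psi(x^qy)=x\Psi(y)$. Assume that $q\,\nu(\Psi x)\leq\nu(x)+\ell$ for all $x$. Let $f\in A$ satisfy $\bar\nu(f)>-\infty$. Then there is a semivaluation $u\geq-\nu$ with $u(f)=-\bar\nu(f)$ and $q\,u(\Psi x)\geq u(x)-\ell$ for all $x$.
\end{lem}

\begin{proof}
Call a function on $A$ \emph{compatible} if it satisfies the inequality assumed for $\nu$. We first show that $\bar\nu$ is compatible. Let $t>\bar\nu(x)$, and put $\nu'(y)=\sup_{j\geq0}(\nu(x^jy)-jt)$. This function is compatible and submultiplicative. It satisfies $\nu\leq\nu'\leq\nu+O(1)$ and $\nu'(xy)\leq\nu'(y)+t$. Hence
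\[
q\,\nu'(y\Psi x)\leq\nu'(y^qx)+\ell\leq q\,\nu'(y)+t+\ell.
\]
Iterating gives $q\,\bar\nu(\Psi x)\leq t+\ell$.

Let $\mu$ be a compatible seminorm with $\mu=\bar\mu$, and let $\mu(y)>-\infty$. Put $\mu_y(x)=\lim_j(\mu(y^jx)-j\mu(y))$. Then $\mu_y\leq\mu$ is a spectral seminorm with $\mu_y(yx)=\mu(y)+\mu_y(x)$ and $\mu_y(1)=0$. It is compatible because $y^j\Psi x=\Psi(y^{qj}x)$.

Consider the compatible spectral seminorms $\mu\leq\bar\nu$ with $\mu(1)=0$ and $\mu(fx)=\bar\nu(f)+\mu(x)$ for all $x$. One of them is $\bar\nu_f$, and Zorn's lemma gives a minimal one $\mu$. Then $\mu_y=\mu$ whenever $\mu(y)>-\infty$, so $\mu$ is multiplicative. Put $u=-\mu$.
\end{proof}

\section{Approximation by prime divisors}

In this section we prove Theorem \ref{t-approx}. After stating it, we carry out the three steps described in the introduction in Subsections \ref{ss-level}--\ref{ss-decay}. They are combined in Subsection \ref{ss-proof}.

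\subsection{Filtered fields}

\begin{dfn}
A \emph{filtered field} consists of a function field $K/k$, a Cartier operator $\Phi$, and an increasing right-continuous family $(R_t)_{t\geq0}$ of finite-dimensional $k$-subspaces of $K$. We require that $1\in R_0$, that $R_sR_t\subset R_{s+t}$, and that $R=\bigcup R_t$ has fraction field $K$. It has \emph{size} $D\geq1$ if
\[
[K:K^p]\leq D,\qquad R_D\text{ contains a transcendence basis},\qquad\Phi(R_t)\subset R_{t/p+D}.
\]
It is \emph{$D$-bounded} if in addition $\dim R_t\leq Dt^D$ for $t\geq1$.
\end{dfn}

For $0\neq h\in R$, let $\deg h$ be the least $t$ with $h\in R_t$. We write $d_t$ for $d_{R_t}$. Let $\|v-w\|$ be the least $\sigma\in[0,\infty]$ such that $d_t(v,w)\leq\sigma t$ for all $t$, and put $\|v\|=\|v-0\|$.

\begin{thm}\label{t-approx}
For every $D$ and $0<\epsilon<1$ there is $\eta>0$ with the following property. Take a $D$-bounded filtered field. Let $\phi$ be a real function on its valuations of finite norm, with $\phi(tv)=t\phi(v)$ for $t>0$ and $|\phi(v)-\phi(w)|\leq D\|v-w\|$. Suppose that a valuation $v$ with $0<\|v\|<\infty$ satisfies $a(v)-\phi(v)\leq\eta\|v\|$. Then there are a divisorial valuation $\ord_E$ and $b>0$ such that
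\[
a(\ord_E)-\phi(\ord_E)<\epsilon,\qquad\|b^{-1}\ord_E-v\|\leq\epsilon\|v\|.
\]
\end{thm}

In the rest of this section, constants depend only on $D$ unless stated otherwise.

\begin{lem}\label{l-basic}
Take a filtered field of size $D$.
\begin{enumerate}
\item $R_C$ contains a $p$-basis. For each $p$-basis $g$ of bounded degree there are nonzero $c,y_a\in R_C$ $(a<p)$ such that $\Phi=\Phi_{dg}(c\,\cdot)$ and every $h\in K$ satisfies
\begin{equation}\label{e-expand}
c^{q-1}h=\sum_{a<q}h_a^qg^a.
\end{equation}
Here $h_a$ is obtained from $h$ by $e$ of the operators $\Phi(y_a\,\cdot)$. In particular $h\in R_t$ implies $h_a\in R_{t/q+C}$.
\item There is a nonzero \emph{test element} $c_0\in R_C$ with the following property. Let $\tau>0$, and let $v$ be a semivaluation on $R$ with $v(x)\geq-\tau\deg x$, $p\,v(\Phi x)\geq v(x)-\tau$ and $v(c_0)\leq\tau$. Then $v$ is a valuation of finite norm. In the $D$-bounded case, $\|v\|\leq C\tau$.
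\item In the $D$-bounded case, $t^n/C\leq\dim R_t\leq Ct^n$ for $t\geq1$.
\item In the $D$-bounded case, let $\kappa,t\geq1$ and let $g_1,\dots,g_n\in R_\kappa$ be a transcendence basis. Then $[K:k(g)]\leq C\kappa^n$, and each $x\in R_t$ satisfies a nontrivial polynomial relation with $g$ of degree $\leq C\kappa^nt$. Hence, if $g$ is independent for a valuation $\bw$ of any rank and $x\neq0$, then $\bw(x)=\langle m,\bw(g)\rangle$ for some $m\in\Q^n$ with $|m|\leq C\kappa^nt$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $y\subset R_D$ be a transcendence basis, and let $e_j\in R$ form a basis of $K/k(y)$. The elements $\Phi^e(by^ae_j)$ with $b\in k$ and $a<q$ span $K=\Phi^e(K)$ over $k(y)$. For $e\gg0$ they lie in $R_C$. So $R_C$ generates $K$ and contains a $p$-basis.

Given $g$, write $\Phi=\Phi_{dg}(c\,\cdot)$. Then $c=\sum_{a<p}\Phi(g^{p-1-a})^pg^a\in R_C$. With $y_a=c^{p-2}g^{p-1-a}$ we have $h/c=\sum_{a<p}(\Phi(y_ah)/c)^pg^a$. Iterating gives \eqref{e-expand}.

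(2) Fix $C$ so large that $V=R_C$ is stable under the operators $\Phi(y_a\,\cdot)$, and that $h_a\in V$ for $h\in R_q$. For $0\neq x\in V$ let $U(x)\subset V$ be the smallest stable subspace containing $x$.

Let $h$ be a product of finitely many nonzero elements of $V$, and write $h=xx'$ with $x$ one of the factors. Multiplying the expansions of $x$ and $cx'$ shows that $ch_a\in R_{C'}U(x)$ for $q\gg0$, with $C'$ bounded. Some $h_a$ is nonzero. So the subspaces $R_{C'}U(x)$ of $R_{C+C'}$ have nonzero finite intersections, and therefore a common element $c_0\neq0$.

Now $v(\Phi(y_ax))\geq v(x)/p-C\tau$, and $U(x)$ is generated from $x$ in at most $\dim V$ steps. So $v(c_0)\leq\tau$ gives $v(x)\leq Cp^{\dim V}\tau$. For $0\neq h\in R_q$ choose $h_a\neq0$; then $v(h)\leq q(v(h_a)+C\tau)$.

(3) The lower bound comes from the transcendence basis. The map $h\mapsto(h_a)_a$ is injective and $q^{-1}$-linear, so $[k:k^q]\dim R_q\leq[K:K^q]\dim V$.

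(4) If $J$ elements of $R$ are linearly independent over $k(g)$, then $Jt^n/n!\leq\dim R_{t\kappa+O(1)}$ for $t\gg0$, so $J\leq C\kappa^n$. The monomials $x^jg^a$ with $j\leq J$ and $|a|\leq Jt$ lie in $R_{2Jt\kappa}$, so they are linearly dependent once $J\geq C\kappa^n$. For the last claim, view the relation as a polynomial in $x$; two of its terms have the same value.
\end{proof}

By (1) and (2), every valuation of finite log discrepancy has finite norm.

\begin{dfn}
For $h\in R$ with $\Phi h\neq0$, put
\[
\delta(v;h):=a(v)-\frac{v(h)-p\,v(\Phi h)}{p-1}\geq0,\qquad\delta_\lambda(v):=\min_{h\in R_\lambda,\ \Phi h\neq0}\delta(v;h).
\]
For $\kappa\geq1$, a valuation has \emph{level} $\leq\kappa$ if it has $n$ independent elements in $R_\kappa$.
\end{dfn}

Every Abhyankar valuation has finite level. Let $w$ have level $\leq\kappa$, and let $\wt R_t\subset\wt K$ be the span of the initial forms of elements of $R_t$. Then $\dim\wt R_t=\dim R_t$, and $(\wt K,\wt\Phi,(\wt R_{t\kappa})_t)$ has size $D$. By Lemma \ref{l-basic}(1), $\wt R_{C\kappa}$ spans $\wt K$ over $\wt K^p$, so $\wt\Phi$ does not vanish on it. In other words,
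\begin{equation}\label{e-witness}
\delta_{C\kappa}(w)=0.
\end{equation}

\subsection{Lowering the level}\label{ss-level}

Theorem \ref{t-approx} is vacuous for $n=0$. From now on we assume it for transcendence degree less than $n$, and we work with a $D$-bounded filtered field of transcendence degree $n\geq1$.

\begin{lem}\label{l-tiny}
For each $C'$ there is $C''$ with the following property. Let $\lambda\geq1$ and $\kappa\geq C''\lambda$. Let $w$ have level $\leq C'\kappa$, and let $g_1,\dots,g_r\in R_\lambda$ be independent for $w$, with $r\geq1$. Let $B$ be the algebraic closure of $B_0=k(\wt g_1,\dots,\wt g_r)$ in $\wt K$. Assume that $\wt R_{\kappa-1}\subset B$, and that $h\in R_\kappa$ has $\wt h\notin B$. Then $\wt K/B$ has a divisorial valuation $\ord_E$ with $\ord_E(\wt h)<0$ and $a_{\wt\Phi}(\ord_E)\leq0$.
\end{lem}

\begin{proof}
Here constants may depend on $C'$. Put $A_t=B_0\wt R_{t\kappa}$, $A=\bigcup A_t$ and $\ell=(D+n\lambda)/\kappa$. The spaces $k\wt g^a$ with $a<p$ span $B_0$ over $B_0^p$, so $\wt\Phi(A_t)\subset A_{t/p+\ell}$. Thus $(\wt K/B_0,\wt\Phi,A_t)$ has size $C$.

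As $B/B_0$ is finite, there is $0\neq x\in A$ with $xB\subset A_m$ for some $m$. Expand $x$ by \eqref{e-expand} with $q\geq m$, and let $c_1$ be a nonzero $x_a$. Since $bx_a=(b^qx)_a$, we have $c_1B\subset A_C$. Put $R'_t=BA_t$ and $\Phi'=\wt\Phi(c_1\,\cdot)$. Multiplying a $B$-basis of $R'_t$ chosen in $\wt R_{t\kappa}$ by $\wt R_{\kappa-1}\subset B$ gives
\[
\dim_BR'_t\leq\frac{\dim R_{(t+1)\kappa}}{\dim R_{\kappa-1}}\leq C(t+1)^n.
\]
Hence $(\wt K/B,\Phi',R'_t)$ is $C$-bounded, of transcendence degree $n-r<n$. Norms below refer to this filtered field. Let $c_0$ be its test element.

Let $\nu$ be the degree function of $A$, and put $f=\wt h^Nc_0c_1\in A$. Complete $\wt h$ to a transcendence basis in $R'_C$, and extend the monomial valuation with weights $(-1,0,\dots,0)$ to $\wt K$. This valuation has norm $\leq C$ by Lemma \ref{l-basic}(4), so $\bar\nu(f)\geq N/C-C$. Fix a bounded $N$ with $\bar\nu(f)\geq\nu(c_0c_1)+1$.

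Lemma \ref{l-boundary} gives a semivaluation $u\geq-\nu$ on $A$ with $u(f)=-\bar\nu(f)$ and $p\,u(\wt\Phi x)\geq u(x)-p\ell$. Then $u(\wt h)\leq-1/N$ and $u(c_0c_1)\leq N$. We may assume that $c_0$ is divisible in $R'$ by $c_1^2$, since bounded multiples of test elements are test elements after enlarging $C$. Then $c_1$ divides $f$ in $A$, so $|u(c_1)|\leq C$. Hence $u$ extends to $R'\subset A[1/c_1]$. It is trivial on $B_0$, and so on $B$. By Lemma \ref{l-basic}(2), $u$ is a valuation with
\[
1/N\leq\|u\|\leq C,\qquad a_{\wt\Phi}(u)\leq2\ell.
\]

We have $a_{\wt\Phi}=a_{\Phi'}-\phi$ with $\phi(v)=-v(c_1)/(p-1)$. If $C''$ is large, Theorem \ref{t-approx} applies to $u$ with $\epsilon<1/p$ and $\epsilon\|u\|<1/N$. It gives $E$ with $\ord_E(\wt h)<0$ and $a_{\wt\Phi}(\ord_E)<1/p$. The last number lies in $\frac1{p-1}\Z$, so it is $\leq0$.
\end{proof}

\begin{prop}\label{p-level}
There are constants $C_0,C_1,\dots,C_n$ with the following property. Let $1\leq r\leq n$ and $\lambda\geq C_0$. Let $w$ be Abhyankar, and let $g_1,\dots,g_r\in R_\lambda$ be independent for $w$. Then there is a valuation $w'$ of level $\leq C_r\lambda$ such that
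\begin{equation}\label{e-adm}
w'|_{R_\lambda}=w|_{R_\lambda},\qquad a(w')\leq a(w),\qquad g_1,\dots,g_r\text{ are independent for }w'.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{e-expand} we may choose $C_0$ so that the values of a valuation on $R_{C_0}$ bound from below its value on each element of $R$. We use descending induction on $r$, starting with $C_n=1$.

Let $\mathcal W$ be the set of Abhyankar valuations satisfying \eqref{e-adm}. Let $\kappa\geq\lambda$ be the least integer for which there is $h\in R_\kappa$ such that
\[
\mathcal W_h:=\{w'\in\mathcal W\mid g_1,\dots,g_r,h\text{ are independent for }w'\}
\]
is nonempty. Fix such an $h$. By induction, each member of $\mathcal W_h$ can be replaced by one of level $\leq C_{r+1}\kappa$ with the same value at $h$. So it suffices to show that $\kappa<C''\lambda$, where $C''\geq2$ comes from Lemma \ref{l-tiny} with $C'=C_{r+1}$.

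The value $w'(h)$ is bounded below on $\mathcal W_h$. By Lemma \ref{l-finite}, its infimum is the infimum of a linear form over finitely many closed polyhedra, so it is attained. Choose a minimiser $w'$ of level $\leq C_{r+1}\kappa$.

Suppose that $\kappa\geq C''\lambda$. By the minimality of $\kappa$, Lemma \ref{l-tiny} applies to $w'$. Apply Lemma \ref{l-direction} to the resulting valuation $u=\ord_E$. It is trivial on $B\supset\wt R_\lambda$, and $u(\wt h)<0$. So $g_1,\dots,g_r,h$ are independent for $(w',u)$, and $w'_t\in\mathcal W_h$. But $w'_t(h)<w'(h)$, a contradiction.
\end{proof}

We will use the case $r=1$, which applies whenever $w$ is not identically zero on $R_\lambda\setminus\{0\}$.

\subsection{A bound for distances}

\begin{lem}\label{l-dist}
For $\lambda\geq1$ and valuations $v,w$, we have
\[
\|v-w\|\leq\frac C\lambda\big(\delta_\lambda(v)+\delta_\lambda(w)+d_{C\lambda}(v,w)\big).
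\]
\end{lem}

\begin{proof}
We use only that the filtered field has size $D$. So we may replace $R_t$ by $R_{t\lambda}$ and assume that $\lambda=1$. Take $g,c$ as in Lemma \ref{l-basic}(1). Let $f\in R_1$ with $\Phi f\neq0$, and put $h=cf/(\Phi f)^p$. Then $\Phi_{dg}(h)=1$. In $(1-hs^{p-1})^{p-1}$, the only term whose exponent of $s$ is $-1$ modulo $p$ is $hs^{p-1}$. Hence the form
\[
\eta=\frac{dg\wedge ds}{1-hs^{p-1}}
\]
on $K(s)$ is fixed by $\mathrm{Car}$. Filter $K(s)$ by $R'_t=\sum_{j\leq t}R_ts^j$. This is a filtered field of size $C$.

We claim that $\eta$ is a sum of forms $d\log g'$, where the $g'$ are $p$-bases of $K(s)$ contained in $R'_C$. Otherwise, take a sequence of counterexamples with $C\to\infty$, and form the ultraproduct of the fields $K$. Let $F$ be the subfield generated by the sequences of elements of $R$ of bounded degree. By \eqref{e-expand}, $g$ is a $p$-basis of $F$, and $h\in F$. Theorem \ref{t-BKG} for $F(s)$ writes $\eta$ as a sum of logarithmic forms. By multilinearity, their entries can be taken to be sequences of bounded degree in $R'$. This is an identity between finitely many Jacobians with respect to $(g,s)$, so it holds in almost all of the fields. This proves the claim.

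Choose $f$ with $\delta(v;f)=\delta:=\delta_1(v)$. Give both $v$ and $w$ the Gauss extension in which $s$ has the value $-v(h)/(p-1)$. By \eqref{e-basic}, $a_{\Phi_\eta}(v)=\delta$. By \eqref{e-basic} and the ultrametric inequality, one of the $g'$ has $a_{\Phi_{d\log g'}}(v)\leq\delta$.

Let $0\neq x\in R_q$. Expand $c'^{q-1}x=\sum x_a^qg'^a$ by \eqref{e-expand}, with $c',x_a\in R'_C$. Since $x_a=\Phi_{d\log g'}^e(c'^{q-1}xg'^{-a})$, we have
\[
v(x_a^qg'^a)\geq v(c'^{q-1}x)-q\delta.
\]
On $R'_C$ the valuations $v$ and $w$ differ by at most $d_C(v,w)$. Therefore $w(x)\geq v(x)-Cq(\delta+d_C(v,w))$. Apply this to high powers of a given element of $R$, and then exchange $v$ and $w$.
\end{proof}

\begin{cor}\label{c-dist}
There are constants $C_*\geq C_0$ and $M$ with the following property. Let $\lambda\geq1$, $\delta\geq\delta_\lambda(v)$ and $\|v\|>M\delta/\lambda$, and put $\mu=C_*\lambda$. If $d_\mu(w,v)\leq\delta$, then $w$ is not identically zero on $R_\mu\setminus\{0\}$. If moreover $a(w)\leq a(v)+\delta$, then $\|w-v\|\leq M\delta/\lambda$.
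\end{cor}

\begin{proof}
For the first claim, apply Lemma \ref{l-dist} to $v$ and the trivial valuation. For the second, note that $\delta_\lambda(w)\leq5\delta$.
\end{proof}

\subsection{Decay of the error}\label{ss-decay}

\begin{prop}\label{p-decay}
There is a constant $C$ with the following property. Let $0<\theta\leq1/C$, $\lambda\geq1/\theta$ and $\delta>0$, and put $\sigma=M\delta/\lambda$. Let $v$ be a valuation with $\delta_\lambda(v)\leq\delta$ and $\|v\|>\sigma$. Assume that
\begin{equation}\label{e-min}
a(w)\geq a(v)-\theta\delta/3\quad\text{for all Abhyankar $w$ with }\|w-v\|\leq\sigma.
\end{equation}
Then $\delta_{C\lambda}(v)\leq C\theta^{1/(n+2)}\delta$.
\end{prop}

\begin{proof}
Put $\zeta=\theta^{1/(n+2)}$ and $\mu=C_*\lambda$. For $0\leq\rho\leq n+1$ put $\theta_\rho=\theta/\zeta^\rho$ and $\mu_\rho=C_\dagger^\rho\mu$, where $C_\dagger$ is a large constant depending only on $D$.

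\smallskip
\emph{Step 1. Choice of a valuation $w$ near $v$.}
For a finite set $\MH\subset R_{\mu_\rho}\setminus\{0\}$, define
\[
\MP_\MH:=\{(w|_\MH,\alpha,\beta)\mid w\text{ Abhyankar},\ a(w)\leq\alpha,\ d_\mu(w,v)\leq\beta\leq\delta\}\subset\R^\MH\times\R^2.
\]
By Corollary \ref{c-dist} and Proposition \ref{p-level}, valuations of level $\leq C_1\mu_\rho$ suffice in this definition. By Lemma \ref{l-finite}, $\MP_\MH$ is then a finite union of closed polyhedra defined over the countable field $Q=\Q(v(K^\times),\theta,\delta)$.

Call a point of $\MP_\MH$ \emph{low} if $\alpha+\theta\beta<a(v)+\theta\delta/3$. If $w$ gives a low point, then $\|w-v\|\leq\sigma$ by Corollary \ref{c-dist}. So \eqref{e-min} gives $\alpha\geq a(v)-\theta\delta/3$ and $\beta<\delta$.

A \emph{$\rho$-datum} consists of a set $\MH\subset R_{\mu_\rho}\setminus\{0\}$ as above, a low point $P\in\MP_\MH$ and a linear form $\Lambda=\alpha+\theta\beta+\Lambda_1$ over $Q$, such that
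\begin{itemize}
\item $\Lambda_1$ does not involve $\beta$ and has $\ell^1$-norm at most $\theta_\rho$;
\item $P$ is a local minimum of $\Lambda$ on $\MP_\MH$;
\item the coordinates of $P$ have transcendence degree at least $\rho$ over $Q$.
\end{itemize}
Low points exist by Lemma \ref{l-density}, so minimising $\alpha+\theta\beta$ on $\MP_\emptyset$ gives a $0$-datum. In any datum, $\Lambda$ has positive coefficients at $\alpha$ and $\beta$. Hence every $w$ that gives $P$ satisfies $\alpha=a(w)$ and $\beta=d_\mu(w,v)$. The coordinates of $P$ then lie in the $\Q$-span of $w(K^\times)$ and $v(K^\times)$, so $\rho\leq n$.

Fix a datum with $\rho$ maximal, and a valuation $w$ of level $\leq\kappa:=C_1\mu_\rho$ that gives $P$. We may enlarge $\MH$ inside $R_{\mu_{\rho+1}}$ and lift $P$ by means of $w$. It remains a local minimum of $\Lambda$.

Let $L$ be a rational linear form in $\alpha$ and the coordinates of the enlarged $\MH$. Assume that $L(P)=0$ and that $L$ has $\ell^1$-norm at most $\theta_{\rho+1}/2$. We claim that
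\begin{equation}\label{e-sharp}
P\text{ is a local minimum of }\Lambda-L.
\end{equation}
Otherwise, let $t\in[0,1)$ be the largest number such that $P$ is a local minimum of $\Lambda-tL$. The tangent cone of $\MP_\MH$ at $P$ is a finite union of polyhedral cones over $Q$. So $t\in Q$, and on some ray of this cone we have $L>0$ and $\Lambda-tL=0$. Thus one of the polyhedra has a face through $P$ on which $\Lambda-tL$ is constant and $L$ is not identically zero. This face is defined over $Q$. It has dimension at least $\rho+1$, because its section by $L=0$ contains $P$. A $Q$-generic point of the face close to $P$ is low and is a local minimum of $\Lambda-tL$. This is a $(\rho+1)$-datum, a contradiction.

\smallskip
\emph{Step 2. A direction at $w$ that points towards $v$.}
We take initial forms with respect to $w$. For $0\neq h\in R$ put
\[
\nu_0(h)=w(h)-v(h)+2\sigma\deg h,\qquad\text{so that}\quad\sigma\deg h\leq\nu_0(h)\leq3\sigma\deg h.
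\]
For $0\neq x\in\wt R$, let $\nu(x)$ be the minimum of $\max_j\nu_0(h_j)$ over all expressions $x=\sum\wt h_j$. This is a seminorm with $0\leq\nu\leq3\sigma t$ on $\wt R_t\setminus\{0\}$. Put $\ell=(p-1)\theta\delta+2pD\sigma$, so that $\ell\leq C\theta\delta$. If $\wt\Phi(\wt h)\neq0$, then $w(h)-p\,w(\Phi h)=(p-1)a(w)$. With \eqref{e-min} this gives
\begin{equation}\label{e-loss}
p\,\nu_0(\Phi h)-\nu_0(h)\leq\ell-(p-1)\delta(v;h).
\end{equation}
In particular $p\,\nu(\wt\Phi x)\leq\nu(x)+\ell$ for all $x$.

We choose the following elements.
\begin{itemize}
\item By \eqref{e-witness}, an element $f_1\in R_{C\kappa}$ with $\delta(w;f_1)=0$. Put $f_2=\Phi f_1$ and $\xi=\wt f_1/\wt f_2^{\,p}$, so that $\wt\Phi(\xi)=1$. The constant $C_\dagger$ is chosen so that $R_{\mu_{\rho+1}}$ contains $f_1$, $f_2$ and $R_\kappa$.
\item Elements $g_1,\dots,g_r\in R_\kappa$ whose values form a basis of the $\Q$-span of $w(R_\kappa\setminus\{0\})$, with determinant of largest absolute value. Every value of $w$ on $R_\kappa\setminus\{0\}$ is then a combination of the $w(g_j)$ with rational coefficients in $[-1,1]$.
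\item A test element $c_0\in\wt R_{C\kappa}$ for $(\wt K,\wt\Phi,\wt R_{t\kappa})$.
\end{itemize}
Put $s=\wt f_2^{\,2}c_0\wt g_1\cdots\wt g_r$ and $f=\xi s^{p-1}$. Both lie in $\wt R_{C\kappa}$, and $f$ is divisible there by $c_0$ and by each $\wt g_j$.

Lemma \ref{l-boundary} gives $u\geq-\nu$ with $u(f)=-\bar\nu(f)\leq0$. Since $\sigma\kappa\leq C\delta$, we get $|u(\wt g_j)|\leq C\delta$ and $u(c_0)<\infty$. By Lemma \ref{l-basic}(2), $u$ is a valuation of $\wt K$, and $a_{\wt\Phi}(u)\leq\ell$.

\smallskip
\emph{Step 3. We have $|u(\xi)|\leq C\zeta\delta$.}
Let $|u|$ be the maximum of $|u(\wt h)|$ over $0\neq h\in R_\kappa$, and let it be attained at $h=\chi$. Add $\chi$, $f_1$, $f_2$ and the $g_j$ to $\MH$. By Lemma \ref{l-density} for $\wt K$ and Lemma \ref{l-direction}, the vector
\[
\dot P=\big((u(\wt h))_{h\in\MH},\,2\ell,\,|u|\big)
\]
satisfies $P+t\dot P\in\MP_\MH$ for small $t>0$. We have $\Lambda(\dot P)\leq C\theta_\rho(\delta+|u|)$. So \eqref{e-sharp} gives
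\[
|L(\dot P)|\leq C\zeta(\delta+|u|)
\]
for every rational form $L$ of $\ell^1$-norm at most $n+4$ that vanishes at $P$ and does not involve $\beta$.

First let $L$ be the relation that expresses $w(\chi)$ in terms of the $w(g_j)$. We get $|u|\leq C\delta+C\zeta(\delta+|u|)$. As $\zeta$ is small, $|u|\leq C\delta$. Next let $L$ be the relation $a(w)=(w(f_1)-p\,w(f_2))/(p-1)$. We get $|2\ell-u(\xi)/(p-1)|\leq C\zeta\delta$, which proves the assertion.

\smallskip
\emph{Step 4. Conclusion.}
Put $x_e=f^{(p^e-1)/(p-1)}s$. Since $fs=\xi s^p$, we have $\wt\Phi(x_{e+1})=x_e$. Apply $p\,\nu(\wt\Phi x)\leq\nu(x)+\ell$ repeatedly and let $e\to\infty$. This gives
\[
\nu(x_1)\leq\frac p{p-1}\big(\bar\nu(f)+\ell\big)=-p\,u(s)+\frac p{p-1}\big(\ell-u(\xi)\big)\leq p\,\nu(s)+C\zeta\delta.
\]
Write $x_1=\sum\wt h_j$ with $\nu_0(h_j)\leq\nu(x_1)$. Since $s=\sum\wt\Phi(\wt h_j)$, some $h=h_j$ satisfies $\wt\Phi(\wt h)\neq0$ and $\nu_0(\Phi h)\geq\nu(s)$. By \eqref{e-loss}, $\delta(v;h)\leq C\zeta\delta$. Finally $\sigma\deg h\leq\nu(x_1)\leq C\sigma\kappa$, so $\deg h\leq C\lambda$.
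\end{proof}

\subsection{Proof of Theorem \ref{t-approx}}\label{ss-proof}

\begin{lem}\label{l-move}
Let $g_1,\dots,g_n\in R_\kappa$ be independent for $w$, and let $\alpha\in\R^n$. There is a valuation $w'$ for which $g$ is independent and
\[
w'(g)=\alpha,\qquad\|w'-w\|\leq C\kappa^n|\alpha-w(g)|,\qquad a(w')\leq a(w)+C\kappa\|w'-w\|.
\]
\end{lem}

\begin{proof}
Put $\beta=\alpha-w(g)$. By Lemma \ref{l-basic}(4), the valuations $w'$ for which $g$ is independent and $w'(g)=w(g)+s\beta$ with $s\in[0,1]$ form a compact set for pointwise convergence. Fix a finite set $\MH\subset R\setminus\{0\}$. Take the largest $s$ for which some such $w'$ satisfies
\[
|w'(x)-w(x)|\leq C\kappa^ns|\beta|\max(1,\deg x)\qquad(x\in\MH).
\]
Suppose that $s<1$. Extend the monomial valuation of $k(\wt g)$ with weights $\beta$ to a valuation $u$ of the field $\wt K$ of $w'$. Then $g$ is independent for $(w',u)$, and Lemma \ref{l-basic}(4) gives $|u(\wt x)|\leq C\kappa^n|\beta|\max(1,\deg x)$. So Lemma \ref{l-direction} allows us to increase $s$. Hence $s=1$.

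By compactness, one $w'$ works for all $\MH$. Taking powers of $x$ gives the bound on $\|w'-w\|$. The last inequality follows from \eqref{e-witness} for $w'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-approx}]
Put $\psi=a-\phi$ and normalise $\|v\|=1$. Suppose that $\psi(v)\leq\eta\leq1$ and that the conclusion fails. We derive a contradiction when $\eta$ is small in terms of $D$ and $\epsilon$.

Let $w$ have $n$ independent elements $g_j\in R_\kappa$, and let $\|w-v\|\leq\epsilon/2$. Put $Q=\lceil C'\kappa^{2n+1}/\epsilon\rceil$ with $C'$ large. Dirichlet's theorem gives $m\leq Q^n$ and $\alpha\in\frac1m\Z^n$ with $|\alpha-w(g)|\leq1/(mQ)$. The valuation $w'$ of Lemma \ref{l-move} satisfies $\|w'-v\|\leq\epsilon$ and $\psi(w')\leq\psi(w)+C\kappa^{n+1}/(mQ)$. It is nontrivial, so $w'=b^{-1}\ord_E$ with $b\leq m[K:k(g)]\leq Cm\kappa^n$. By assumption $\epsilon\leq b\psi(w')\leq b\psi(w)+\epsilon/2$. Therefore
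\begin{equation}\label{e-liouville}
\psi(w)\geq c\,\kappa^{-N},\qquad N=2n(n+1),
\end{equation}
with $c=c(D,\epsilon)>0$. In particular $\psi>0$ on all Abhyankar valuations within distance $\epsilon/2$ of $v$.

Let $C_\sharp\geq2$ be the constant of Proposition \ref{p-decay}. Put $\tau=C_\sharp^{-N}/2$, and fix $\theta\leq1/C_\sharp$ with $C_\sharp\theta^{1/(n+2)}\leq\tau$. Since $a(v)\leq D+1$ and $\Phi(R_C)\neq0$, there is a constant $\gamma_0$ with $\delta_\lambda(v)\leq\gamma_0$ for all $\lambda\geq C$. Fix $\lambda_0\geq\max(C,1/\theta)$ with $M\gamma_0/\lambda_0\leq\epsilon/2$ and $DM/\lambda_0\leq\theta/6$. Put $\lambda_j=C_\sharp^j\lambda_0$ and $\gamma_j=\tau^j\gamma_0$. Fix $J$ with
\[
3\gamma_J<c\,(C_1C_*\lambda_J)^{-N},
\]
and let $\eta\leq\theta\gamma_J/6$.

Let $j\leq J$, and let $w$ be Abhyankar with $\|w-v\|\leq M\gamma_j/\lambda_j$. Then
\[
a(w)>\phi(w)\geq\phi(v)-\theta\gamma_j/6\geq a(v)-\theta\gamma_j/3.
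\]
So Proposition \ref{p-decay} gives $\delta_{\lambda_j}(v)\leq\gamma_j$ for $j\leq J$, by induction on $j$. By Lemma \ref{l-density}, Corollary \ref{c-dist} and Proposition \ref{p-level}, there is a valuation $w$ of level $\leq C_1C_*\lambda_J$ with $a(w)\leq a(v)+\gamma_J$ and $\|w-v\|\leq M\gamma_J/\lambda_J$. Then $\psi(w)\leq3\gamma_J$, which contradicts \eqref{e-liouville}.
\end{proof}

\section{Fibrations with bounded generic fibres}\label{s-fib}

We now construct the subfields over which Theorem \ref{t-approx} will be applied. In this section $k$ is algebraically closed and $g_1,\dots,g_n$ is a $p$-basis of $K$. For $h\in K$ we define $h_a$ by $h=\sum_{a<q}h_a^qg^a$.

A finite-dimensional subspace $S\subset K$ is \emph{stable} if it contains $1$ and the $g_j$, generates $K$, and contains $h_a$ for all $h\in S$, all $q$ and all $a<q$. We write $S^t$ for the span of the products of $t$ elements of $S$.

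\begin{prop}\label{p-fib}
Take a sequence of triples $(K/k,g,S)$ with $n$ fixed and $S$ stable. After passing to a subsequence, there are a constant $C$, positive numbers $\zeta\to0$ and finite-dimensional subspaces $\Gamma\subset K$ containing $1$, such that $B:=k(\Gamma)$ satisfies the following.
\begin{enumerate}
\item $\dim_BBS\leq C$.
\item $c\Gamma\subset S^C$ for some nonzero $c\in S^C$.
\item For each member of the sequence and all $q\gg0$, there is a set $W\subset B$ that spans $B$ over $B^q$ and satisfies $v(W)\geq\lceil\zeta q\rceil\min v(\Gamma)$ for every valuation $v$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Omega\supset k$ be algebraically closed of infinite transcendence degree, and put $U=\Spec k[S]\times_k\Omega$. Call $x\in U(\Omega)$ \emph{generic} if it comes from a $k$-embedding $K\to\Omega$. Generic points are conjugate under $\operatorname{Aut}(\Omega/k)$, and $g-g(x)$ is a regular system of parameters at such a point. Let $I_j(x)\subset S_\Omega$ be the space of functions that vanish to order $\geq j$ at $x$. Let $Z_j(x)\subset U$ be its zero set, which increases with $j$.

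Each $h\in S_\Omega$ can be written as $\sum_{a<q}h_a'^{\,q}(g-g(x))^a$ with $h'_a\in S_\Omega$. The Taylor series of these terms at $x$ have disjoint supports. Hence
\begin{equation}\label{e-naka}
h\in I_{q(j+n)}(x)\quad\Longrightarrow\quad h'_a\in I_j(x)\text{ for all }a.
\end{equation}

\emph{Step 1. The fibres.}
After passing to a diagonal subsequence, $\dim_xZ_j(x)$ is eventually constant for each $j$. This eventual value equals some $d$ for all $j\geq j_0$, where $j_0$ is a power of $p$. Statements below that involve a fixed $j$ hold sufficiently far along the sequence.

Let $j\geq j_0$ be a power of $p$, and let $Z$ be a $d$-dimensional component of $Z_j(x)$ through $x$. By dimension, $Z$ is also a component of $Z_{j(j+n)}(x)$. Let $y\in Z(\Omega)$ be generic in $Z$ over the algebraic closure of $k(x)$. It specialises to $x$, so it is a generic point of $U$. By \eqref{e-naka} with $q=j$, we have $I_{j(j+n)}(x)\subset I_j(y)$. Therefore $Z_j(y)\subset Z$ near $y$, and equality holds by dimension.

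Conjugating $y$ to $x$, we find that $Z_j(x)$ has a unique component $Z_x$ through $x$. It does not depend on $j\geq j_0$, and $Z_y=Z_x$ for $y$ generic in $Z_x$.

\smallskip
\emph{Step 2. Bounded equations for the fibres.}
Regard $U$ as a subvariety of the affine space of linear forms $\xi$ on $S_\Omega$ with $\xi(1)=1$. It satisfies the equations
\[
\xi(h)=\sum_{a<p}\xi(h_a)^p\prod_j\xi(g_j)^{a_j}\qquad(h\in S).
\]
The scheme they define has tangent spaces of dimension at most $n$, so it equals $U$ near $x$.

Identify $K$ with a subfield of $\Omega$ by $x$. The affine subspace cut out by $I_{j_0}(x)$ is parametrised by
\[
\xi(h)=\ell_h(z):=h+\sum_{0<|a|<j_0}z_a\,\partial^{[a]}h,
\]
where the $\partial^{[a]}$ are the Hasse derivatives with respect to $g$. Expanding $h$ with $q=j_0$ shows that $\partial^{[a]}h\in S^C$. So the inverse image $Z'$ of $Z_x$ in the $z$-space is the unique component through the origin of a set defined by polynomials with coefficients in $S^C$. Their degrees and the number of variables are bounded, and hence boundedly many of them suffice.

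The space of affine forms that vanish on $Z'$ is a first-order definable function of these coefficients. By quantifier elimination in algebraically closed fields of characteristic $p$, such a function is piecewise a $q_0$-th root of a rational function, with $q_0$ a fixed power of $p$. Choose $e_1=1,e_2,\dots,e_\rho\in S$ that restrict to a basis of $S_\Omega|_{Z_x}$, so that $\rho\leq C$. For $h\in S$ write $h|_{Z_x}=\sum\beta_l(h)e_l|_{Z_x}$ with $\beta_l(h)\in\Omega$. This means that $\ell_h-\sum\beta_l(h)\ell_{e_l}$ vanishes on $Z'$. By Cramer's rule,
\[
\gamma_l(h):=\beta_l(h)^{q_0}\in c^{-1}S^C
\]
for a nonzero $c\in S^C$ that does not depend on $h$.

Let $\Gamma$ be the $k$-span of all the $\gamma_l(h)$. Then $1\in\Gamma$, and (2) holds. Evaluating at $x$ gives
\begin{equation}\label{e-gamma}
h^{q_0}=\sum_l\gamma_l(h)e_l^{q_0}.
\end{equation}
So $S\subset\sum B^{1/q_0}e_l$, and $\dim_BBS\leq q_0^n\rho$. This is (1).

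\smallskip
\emph{Step 3. Positivity on the base.}
We may assume that $B\neq k$. Let $T$ be the normalisation of the projective variety defined by $\Gamma$, and let $A$ be the ample divisor on $T$ cut out by the section $1\in\Gamma$. The rational map $\pi\colon U\dashrightarrow T_\Omega$ is defined and flat at $x$, and $t=\pi(x)$ is a smooth point. An automorphism of $\Omega/k$ that takes $x$ to a generic point of $Z_x$ preserves $Z_x$, by Step 1. So it fixes each $\beta_l(h)$. Hence $\pi(Z_x)=t$.

Extend $\gamma_l$ semilinearly to $S_\Omega\to\Gamma_\Omega$, so that \eqref{e-gamma} still holds. The functions $e_l^{q_0}$ are linearly independent on $Z_x$, and so in $\MO_{U,x}/\m_t\MO_{U,x}$. If $h\in I_{j_0}(x)$, then $h|_{Z_x}=0$. Thus $\gamma_l(h)\in\m_t$ and $h^{q_0}\in\m_t\MO_{U,x}$.

Fix a power $Q$ of $p$ and put $j=Q(j_0+n)$. If $h\in I_j(x)$, then $h^{q_0}\in\m_t^Q\MO_{U,x}$ by \eqref{e-naka}. By flatness, $\gamma_l(h)\in\m_t^Q$ for all $l$. The common zero set of these functions $\gamma_l(h)$ pulls back into $Z_j(x)$, which equals $Z_x$ near $x$. As $\pi$ is open at $x$, the point $t$ is isolated in this zero set. Hence the Seshadri constant of $A$ at $t$ is at least $Q$.

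It follows that $|mA|$ separates $\lfloor mQ/2\rfloor$-jets at $t$ for $m\gg0$ \cite{MS14}. Put $\zeta=2n/Q$ and $W=H^0(T,\lceil\zeta q\rceil A)$. For $q\gg0$, the space $W_\Omega$ surjects onto $\MO_t/\m_t^{[q]}=B\otimes_{B^q}\Omega$. So $W$ spans $B$ over $B^q$. We obtain (3) by letting $Q$ tend to infinity slowly along the sequence.
\end{proof}

\section{Birational boundedness of Fano varieties}\label{s-main}

This section proves the theorems of the introduction. Subsection \ref{ss-setup} applies the previous two sections to a sequence of $\epsilon$-lc varieties. Effective birationality follows in Subsection \ref{ss-bir}, and the bounds on thresholds and volumes in Subsection \ref{ss-alpha}.

\subsection{A uniform bound on generic fibres}\label{ss-setup}

Let $(X,N)$ be as in Theorem \ref{intro-bir}, over a field $k$, and put $K=k(X)$. We may assume that $\epsilon<1$. We regard $H^0(D)=H^0(X,\MO_X(D))$ as a subspace of $K$.

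Let $\kappa$ be the least positive integer such that $H^0(\kappa N)$ spans $K$ over $K^p$. Choose $G\in|\kappa N|$ and a $p$-basis $g_1,\dots,g_n\in H^0(G)$. Put $K_X=\dv(dg)$ and $\Phi=\Phi_{dg}$. Then $K_X+(n+1)G\geq0$, and for every $\Z$-divisor $D$ and every $E$ we have
\begin{equation}\label{e-trace}
\Phi^e\big(\MO_X(K_X+q(D-K_X))\big)\subset\MO_X(D),\qquad A_X(E)=a_\Phi(\ord_E)-K_X(E).
\end{equation}

\begin{lem}\label{l-gen}
If $D$ is a $\Q$-Cartier $\Z$-divisor such that $D-K_X-nG$ is big, then $H^0(D)$ spans $K$ over $k(g)$. In particular $|mN|$ defines a birational map for all $m\geq(n+1)\kappa+2$.
\end{lem}

\begin{proof}
For $q\gg0$, the space $H^0(K_X+q(D-K_X-nG))$ contains a basis $(e_j)$ of $K/k(g)$. The functions $\Phi^e(g^ae_j)$ with $a<q$ span $K$ over $k(g)$ and lie in $H^0(D)$. For the last claim take $D=mN-G$, and multiply by $1,g_1,\dots,g_n$.
\end{proof}

By the lemma there is $G'\in|(n+3)G-K_X|$. Put
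\[
H:=K_X+(2n+2)G+G'\sim(3n+5)\kappa N,\qquad S_t:=H^0(\lfloor t\rfloor H).
\]
Then $H\geq G$ and $-H\leq K_X\leq H$. So \eqref{e-trace} gives $\Phi^e(S_t)\subset S_{t/q+2}$. In the notation of Section \ref{s-fib}, $h_a=\Phi^e(hg^{q-1-a})$. It follows that $S:=S_{n+4}$ is stable, and that $S_t\subset S^{Ct}$ for integers $t\geq1$.

Now take a sequence of such pairs $(X,N)$ with $n$ and $\epsilon$ fixed, and apply Proposition \ref{p-fib}. From here on, constants are uniform along the resulting subsequence. We obtain $B$, $c$ and $\zeta\to0$, and a fixed integer $t_0$, such that for $q\gg0$
\begin{equation}\label{e-W}
c\Gamma\subset S_{t_0},\qquad c^\mu W\subset S_{t_0\mu},\qquad\mu:=\lceil\zeta q\rceil.
\end{equation}

Put $R_t=BS_t$ and $\Phi'=\Phi(c^{np}\,\cdot)$. As $\Gamma^{np}$ spans $B$ over $B^p$, we have $\Phi'(R_t)\subset R_{t/p+C}$. So $(K/B,\Phi',R_t)$ is a $C$-bounded filtered field. Norms below refer to it, and we write $\|E\|$ for $\|\ord_E\|$.

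For a nef and big $\Q$-Cartier $\Z$-divisor $D$, put
\[
D(v):=\sup\{-v(h)/m\mid m\geq1,\ 0\neq h\in H^0(mD)\}.
\]
Then $D(\ord_E)=D(E)$, because $D$ has asymptotic order zero along $E$. If $D\leq2H$, then $D(v)$ is $2$-Lipschitz on the valuations of $K/B$. Choose the sign for which $\pm K_X$ is nef, and define
\[
\psi(v):=a_\Phi(v)\mp\big((H\pm K_X)(v)-H(v)\big).
\]
Then $a_{\Phi'}-\psi$ is homogeneous and $C$-Lipschitz, and $\psi(\ord_E)=A_X(E)\geq\epsilon$. By Theorem \ref{t-approx} there is a constant $\eta>0$ such that
\begin{equation}\label{e-uniform}
\psi(v)\geq\eta\|v\|\quad\text{for all valuations $v$ of $K/B$ of finite norm.}
\end{equation}

\subsection{Effective birationality}\label{ss-bir}

Let $F$ be the normalisation of the closure of $\Spec K$ in $X\times_kB$. It is a normal projective model of $K/B$ with a morphism to $X$.

\begin{lem}\label{l-adj}
Let $E$ be a prime divisor on $F$, let $j\in\Z$, and let $\Theta$ be a positive element of $jN(E)+\Z$. Then $A_X(E)\leq\Theta+C\zeta\|E\|$.
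\end{lem}

\begin{proof}
Let $U=\Spec O$ be an affine neighbourhood of the centre of $E$ on $X$, on which some multiples of $N$ and $K_X$ are principal. Then $\MO_{F,E}$ is a localisation of the normalisation of $BO$. Let $c'\neq0$ lie in the conductor of $BO$.

Put $D=-jN$ and $D_q=K_X+q(D-K_X)-t_0\mu H$. The divisors $D_q|_U$ lie in finitely many linear equivalence classes. So there is $y\in H^0(U,D_q)$ with $\ord_E(y)=-D_q(E)+O(1)$ as $q\to\infty$. By \eqref{e-trace} and \eqref{e-W}, we have $\Phi^e(yc^\mu BO)\subset B\cdot H^0(U,D)$. Hence all elements of $\Phi^e(yc^\mu c'\MO_{F,E})$ have order at least $\lceil jN(E)\rceil$.

Put $b=\ord_E(yc^\mu c')$ and $a=a_\Phi(\ord_E)$. Choose $f_0$ with $\Phi(f_0)=1$ and $\ord_E(f_0)=(p-1)a$. Since $\Phi^e(f_0^{(q-1)/(p-1)}x^q)=x$, the set above contains every $x$ of order at least $(b-(q-1)a)/q$. Thus
\[
\frac{b-(q-1)a}q>\lceil jN(E)\rceil-1.
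\]
As $q\to\infty$, the left side tends to $jN(E)-A_X(E)+\zeta(\ord_E(c)+t_0H(E))$. The last term is at most $C\zeta\|E\|$. Finally, $jN(E)-\lceil jN(E)\rceil+1$ is the least positive element of $jN(E)+\Z$.
\end{proof}

\begin{thm}\label{t-bir}
The integer $\kappa$ is bounded in terms of $p$, $n$ and $\epsilon$. Consequently Theorem \ref{intro-bir} and Theorem \ref{intro-main}(1) hold.
\end{thm}

\begin{proof}
The second assertion follows from the first by Lemma \ref{l-gen}. Suppose that $\kappa\to\infty$ along a sequence, and use the notation above.

\smallskip
\emph{Step 1. The transcendence degree $d$ of $K/B$ is positive.}
Otherwise let $(e_j)$ be a basis of $K/B$. Then $\bigcup_jWe_j$ spans $K$ over $K^q$. Put $m=\lceil C'\zeta\kappa\rceil+3$ with $C'$ a large constant. Since $2N-K_X$ is big, \eqref{e-W} shows that for $q\gg0$ a nonzero multiple of this set lies in $H^0(K_X+\frac qp(mN-K_X))$. Applying $\Phi^{e-1}$, we find that $H^0(mN)$ spans $K$ over $K^p$. But $m<\kappa$ far along the sequence.

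\smallskip
\emph{Step 2. A bounded alteration.}
Embed $\Spec B[S]$ in affine space by a basis of $BS$. By Lemma \ref{l-basic}(4), its projective closure is a component of a set defined by equations of bounded degree. Let $Y$ be given by Theorem \ref{t-dJ}, with function field $K'$. For an $\R$-divisor $\Delta=\sum\nu_PP$ on $Y$, put $|\Delta|=\sum|\nu_P|\deg P$. For every divisorial valuation $\ord_E$ of $K/B$ and every extension $v'$ of it to $K'$, we claim that
\begin{equation}\label{e-izumi}
|v'(\Delta)|\leq C\,|\Delta|\,\|E\|.
\end{equation}
We may assume that $\Delta$ is prime of degree $t$. It lies on a hypersurface of degree at most $t$ that does not contain $Y$. So $0\leq v'(\Delta)\leq v'(x)$ for some $x\in K'^\times$ whose polar divisor has degree $\leq Ct$. Count dimensions on $Y$ as in Lemma \ref{l-basic}(4), with a transcendence basis of $K/B$ chosen in $S$. We find that $x$ is a root of a nonzero polynomial with coefficients in $R_{Ct}$. Hence $|v'(x)|\leq Ct\|E\|$.

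\smallskip
\emph{Step 3. The divisor $N$ is close to a numerically trivial divisor on $Y$.}
For a $\Q$-Cartier divisor $D$ on $X$, let $D_Y$ be its pullback under $Y\dashrightarrow X$, which is defined in codimension one. Since $H$ is nef and big and $S_t\subset S^{Ct}$, the divisor $H_Y$ is at most $C$ times the polar divisor of $S$. So $\deg N_Y\leq C/\kappa$.

Put $m=(n+1)\kappa+2$, and choose $D_j\in|(m+j)N|$ for $0\leq j\leq\kappa$. Then $|D_{j,Y}|\leq C$. We may replace $N$ by $D_1-D_0$. Write $N_Y=\sum\nu_PP$, so that $|N_Y|\leq C$. Since $jN\sim D_j-D_0$,
\[
\sum_P\operatorname{dist}(j\nu_P,\Z)\deg P\leq C\qquad(1\leq j\leq\kappa).
\]
For $|\nu|\leq1/2$, the average of $\operatorname{dist}(j\nu,\Z)$ over $1\leq j\leq\kappa$ is at least an absolute constant times $\min(1,\kappa|\nu|)$. Hence the prime divisors $P_1,\dots,P_s$ with $|\nu_P|\geq1/\kappa$ have bounded total degree, and the rest $N''$ of $N_Y$ satisfies $|N''|\leq C/\kappa$.

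Let $\mathsf h$ be the hyperplane class of $Y$. By the Hodge index theorem, a divisor $\Xi$ supported on the $P_l$ is numerically trivial if and only if $\Xi\cdot\mathsf h^{d-1}=0$ and, when $d\geq2$, $\Xi\cdot P_l\cdot\mathsf h^{d-2}=0$ for all $l$. The pairs $(Y,P_l)$ form a bounded family. So these are linear equations with bounded integer coefficients, and $|\Delta\cdot P_l\cdot\mathsf h^{d-2}|\leq C|\Delta|$ for every $\Delta$. The divisor $N_Y-N''\equiv\frac1mD_{0,Y}-N''$ satisfies the equations up to $C/\kappa$. Therefore there is a numerically trivial $\R$-divisor $\Xi$, supported on the $P_l$, with $|N_Y-\Xi|\leq C/\kappa$.

Write $D_0=mN+\dv(x)$. Then $|\frac1m\dv_Y(x)+\Xi|\leq C/\kappa$. Moreover $0\leq D_0(E)\leq C\|E\|$, because every member of $|tH|$ has order at most $2t\|E\|$ along $E$. So \eqref{e-izumi} gives
\begin{equation}\label{e-close}
|N(E)-v'(\Xi)|\leq C\|E\|/\kappa.
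\end{equation}

\smallskip
\emph{Step 4. Conclusion.}
Consider the lattice of numerically trivial $\Z$-divisors supported on the $P_l$ whose coefficients are divisible by $[K':K]!$. It has a basis of bounded size, and its real span contains $\Xi$. By Dirichlet's theorem there are an integer $1\leq j\leq\sqrt\kappa$ and a lattice point $\Lambda$ with $|j\Xi-\Lambda|\to0$. Put
\[
\Theta(v'):=jN(E)-v'(\Lambda)\in jN(E)+\Z.
\]
By \eqref{e-izumi} and \eqref{e-close}, we have $|\Theta(v')|\leq o(1)\|E\|$, uniformly in $v'$.

Let $F'$ be the normalisation of $F$ in $K'$, and take degrees with respect to an ample divisor on it. The divisor on $F'$ induced by $\Lambda$ has degree zero, since $\Lambda$ is numerically trivial. The pullback of $H$ to $F'$ is effective. It is nonzero, because $S$ contains a function that is transcendental over $B$. So the pullback of $N$ has positive degree. Hence $\Theta(v')>0$ for the valuation $v'$ of some prime divisor of $F'$, lying over a prime divisor $E$ of $F$. Lemma \ref{l-adj} gives $A_X(E)\leq o(1)\|E\|$. This contradicts \eqref{e-uniform}.
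\end{proof}

\subsection{Thresholds and volumes}\label{ss-alpha}

\begin{thm}\label{t-alpha}
There is $C=C(p,n,\epsilon)$ such that for every $X$ as in Theorem \ref{intro-main}, every effective $D\sim_\Q-K_X$ and every prime divisor $E$ over $X$, we have $D(E)\leq C\,A_X(E)$. Moreover $(-K_X)^n\leq(nC)^n$.
\end{thm}

\begin{proof}
The volume bound follows from the first assertion, applied to the blowup of a smooth point and to divisors whose multiplicity there approaches $((-K_X)^n)^{1/n}$.

Suppose that $D(E)/A_X(E)\to\infty$ along a sequence. Apply Subsection \ref{ss-setup} with $N\sim L:=-K_X$. By Theorem \ref{t-bir}, $H=bL+\dv(s)$ for a bounded integer $b$ and some $s\in H^0(bL)$. From the definitions, $H(v)=bL(v)+v(s)$ and $\psi(v)=a_\Phi(v)+L(v)$.

The valuation $\ord_E$ need not be trivial on $B$, so we replace it by one that is. Consider the ring
\[
\mathcal R=\bigoplus_{m\geq0}B\cdot H^0(mL)\,T^m\subset K[T].
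\]
For $0\neq x\in\mathcal R$, let $\nu(x)$ be the minimum of $\max_j(-\ord_E(h_j)-m_jL(E))$ over all expressions $x=\sum b_jh_jT^{m_j}$ with $b_j\in B$ and $h_j\in H^0(m_jL)$. This is a seminorm with $\nu\leq0$. It is bounded below by a linear function of the degree in $T$, so $\bar\nu(x)>-\infty$.

Fix $q\gg0$, and put $y=(c\,s^{t_0}T^{bt_0})^\mu$ and $\Psi=\Phi^e(y\,\cdot)$ on $K(T)$. If $m=qm'+q-1$ and $h\in H^0(mL)$, then \eqref{e-basic} and \eqref{e-trace} give $\Phi^eh\in H^0(m'L)$ and
\[
q\big(\ord_E(\Phi^eh)+m'L(E)\big)\geq\ord_E(h)+mL(E)-(q-1)A_X(E).
\]
Since $W$ spans $B$ over $B^q$, \eqref{e-W} now shows that $\Psi(\mathcal R)\subset\mathcal R$ and $q\,\nu(\Psi x)\leq\nu(x)+qA_X(E)$.

Choose a finitely generated $B$-subalgebra $\mathcal R'\subset\mathcal R$ with fraction field $K(T)$. Choose $0\neq f\in\mathcal R'$ such that $\mathcal R'[1/f]$ is regular and $\Psi$ generates its module of $q^{-1}$-linear endomorphisms. Regular $F$-finite rings are strongly $F$-regular, so every nonzero $\Psi$-stable ideal of $\mathcal R$ contains a power of $f$. Hence the semivaluation $u\geq-\nu\geq0$ that Lemma \ref{l-boundary} attaches to $f$ is a valuation of $K(T)/B$. Put $v=u|_K$.

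If $\Phi(h)=1$, then $\Psi(h^{(q-1)/(p-1)}T^{q-1}/y)=1$. Therefore
\[
(q-1)\big(a_\Phi(v)+u(T)\big)\leq u(y)+qA_X(E).
\]
In particular $v$ has finite norm. Since $u\geq0$ on $\mathcal R$, the number $\beta:=u(T)-L(v)$ is nonnegative. We have
\[
u(y)=\mu\big(v(c)+t_0H(v)+bt_0\beta\big)\leq C\mu(\|v\|+\beta).
\]
With \eqref{e-uniform} this gives
\[
\eta\|v\|+\beta\leq\psi(v)+\beta\leq2A_X(E)+C\zeta(\|v\|+\beta).
\]
As $\zeta\to0$, we get $\|v\|+\beta\leq CA_X(E)$ far along the sequence.

Finally, write $tbD=tH+\dv(x)$ with $t$ sufficiently divisible, so that $x\in S_t$. Then
\[
tb\,D(E)\leq u(xs^tT^{tb})=v(x)+tH(v)+tb\beta\leq Ct\,A_X(E).
\]
This contradicts $D(E)/A_X(E)\to\infty$.
\end{proof}

\begin{cor}\label{c-bdd}
Fix $p$, $n$ and $\epsilon$. There is a projective morphism of schemes of finite type over $\mathbb F_p$ such that every $X$ as in Theorem \ref{intro-main} is birational to one of its geometric fibres.
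\end{cor}

\begin{proof}
By Theorems \ref{t-bir} and \ref{t-alpha}, there is a fixed $m$ such that $|-mK_X|$ maps $X$ birationally onto a projective variety of degree at most $m^n(-K_X)^n$, and this number is bounded. Geometrically integral projective varieties of bounded dimension and degree form a bounded family \cite[Proposition 5.3]{Tan24}.
\end{proof}

\begin{thebibliography}{Tem16}

\bibitem[Ale94]{Ale94} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994), 779--810.

\bibitem[BM]{BM} F.~Bernasconi and G.~Martin, \emph{Bounding geometrically integral del Pezzo surfaces}, arXiv:2306.07000.

\bibitem[BD]{BD} S.~Bhutani and S.~Das, \emph{Boundedness of geometrically integral $\epsilon$-klt del Pezzo surfaces}, arXiv:2609.24968.

\bibitem[BTW]{BTW} S.~Bhutani, H.~Tanaka and J.~Waldron, \emph{Boundedness of $\varepsilon$-klt del Pezzo surfaces over imperfect fields}, arXiv:2612.23399.

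\bibitem[Bir19]{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. (2) \textbf{190} (2019), 345--463.

\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. (2) \textbf{193} (2021), 347--405.

\bibitem[Bir23]{Bir23} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023), 47--105.

\bibitem[BK86]{BK86} S.~Bloch and K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES \textbf{63} (1986), 107--152.

\bibitem[BB92]{BB92} A.~Borisov and L.~Borisov, \emph{Singular toric Fano varieties}, Mat. Sb. \textbf{183} (1992), 134--141.

\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[Can]{Can} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[Chr79]{Chr79} G.~Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. \textbf{9} (1979), 141--145.

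\bibitem[Cut]{Cut} S.~D.~Cutkosky, \emph{Local uniformization of Abhyankar valuations}, Michigan Math. J. \textbf{71} (2022); arXiv:2003.06374.

\bibitem[Das]{Das} O.~Das, \emph{On the boundedness of anti-canonical volumes of singular Fano $3$-folds in characteristic $p>5$}, arXiv:1808.02102.

\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[HK03]{HK03} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003), 287--297.

\bibitem[Jia25]{Jia25} X.~Jiang, \emph{On the canonical bundle formula and effective birationality for Fano varieties in char $p>0$}, arXiv:2501.12041.

\bibitem[Jia26]{Jia26} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem[JM12]{JM12} M.~Jonsson and M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.

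\bibitem[Luo]{Luo} H.~Luo, \emph{Effective boundedness of Fano varieties from global $F$-signature}, arXiv:2612.27458.

\bibitem[MS14]{MS14} M.~Musta\c{t}\u{a} and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014), 861--878.

\bibitem[NS]{NS} J.~Novacoski and M.~Spivakovsky, \emph{Key polynomials and pseudo-convergent sequences}, J. Algebra \textbf{495} (2018), 199--219.

\bibitem[Sat]{Sat} K.~Sato, \emph{Boundedness of weak Fano threefolds with fixed Gorenstein index in positive characteristic}, arXiv:2403.02596.

\bibitem[Tan24]{Tan24} H.~Tanaka, \emph{Boundedness of regular del Pezzo surfaces over imperfect fields}, Manuscripta Math. (2024); arXiv:1905.00143.

\bibitem[Tan26]{Tan26} H.~Tanaka, \emph{Unboundedness of regular del Pezzo surfaces over imperfect fields}, arXiv:2611.24087.

\bibitem[Tem16]{Tem16} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer, 2016, 195--285.

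\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. (2) \textbf{191} (2020), 1003--1030.

\bibitem[Zhu]{Zhu} Z.~Zhuang, \emph{Weak boundedness of Fano threefolds with large Seshadri constants in characteristic $p>5$}, arXiv:1711.02803.

\end{thebibliography}

\end{document}
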